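# Landau damping for particles and the lifespan of the mean-field approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ Newtonian particles on $\mathbb T^d$, sampled independently from a solution of the Vlasov equation that undergoes Landau damping. For a potential with $|\widehat W(k)|\approx|k|^{-\gamma}$, we prove that the error of the mean-field approximation up to time $T\le c(\log N)^\gamma$ lies between $N^{-1/2}e^{cT^{1/\gamma}}$ and $N^{-1/2}e^{CT^{1/\gamma}}$. Hence the rate $N^{-1/2+o(1)}$ holds exactly for $T=o((\log N)^\gamma)$. The result covers the Coulomb potential ($\gamma=2$), without regularization when $d=1$ and with an algebraically small cutoff in every dimension. The proof has three ingredients:

1. a linearization around the damped solution, with the plasma echoes controlled by a slowly varying exponent;
2. a lower bound for echo chains, based on their polynomial dependence on the velocity frequency;
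3. a duality argument that converts both bounds into bounds on the sampling noise.

## 1. Introduction

The Vlasov equation treats a plasma as a continuum, although a plasma consists of finitely many particles. We consider $N$ particles on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with
$$
\dot X_i=V_i,\qquad \dot V_i=E_N(t,X_i),\qquad E_N(t,x)=-\frac1N\sum_{j=1}^N\nabla W_N(x-X_j(t)).\tag{1.1}
$$
Here $W_N$ is an even potential $W$, possibly truncated. The initial states $Z_i=(X_i,V_i)(0)$ are independent, with law $f_{\rm in}$. The mean-field approximation of (1.1) is
$$
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla W*\rho,\qquad \rho=\int f\,dv,\qquad f(0)=f_{\rm in}.\tag{1.2}
$$

For smooth potentials the mean-field limit is due to Braun and Hepp [4] and Dobrushin [7]. For the Coulomb potential, see Hauray [12] when $d=1$, and Lazarovici and Pickl [13] with a cutoff. These estimates deteriorate at least exponentially in time, so they stop at $t\sim\log N$. Han-Kwan and Nguyen [11] showed that this scale is optimal near unstable equilibria. Near stable *stationary* states, algebraic times $N^\alpha$ were reached by Caglioti and Rousset [5, 6] and by Duerinckx and Saint-Raymond [8].

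Mouhot and Villani [15] proved that small analytic perturbations of stable equilibria undergo Landau damping; see [2, 9] for Gevrey data. These solutions are not stationary, and the damping is a statement about long times. This raises the question of how long the particles follow them; see the discussion in [16]. For Gevrey data the field decays like $e^{-ct^s}$. It reaches the noise level $N^{-1/2}$ only at $t\sim(\log N)^{1/s}$, beyond the range of the classical estimates.

In this paper, we determine the time scale on which the approximation keeps its natural accuracy. It is longer than $\log N$, but it is not algebraic. The damped solution retains fine filaments, and the echoes they produce amplify the sampling noise. To our knowledge, neither the upper nor the lower bound was known.

Our control of the echoes adapts a gap estimate used in the work of Bedrossian, Zhao and Zi [3] on the long-time collisionless limit of the Vlasov–Poisson–Landau equation. Section 2.2 explains what is borrowed.

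### 1.1. Main results

Fix $\gamma\ge2$, put $\theta=1/\gamma$, and assume
$$
\widehat W(0)=0,\qquad \widehat W(k)\in\mathbb R,\qquad |\widehat W(k)|\le C|k|^{-\gamma}.
$$
The Fourier coefficients of $W_N$ are $w_k=\chi(k/\Lambda)\widehat W(k)$. Here $0\le\chi\le1$ is smooth and even, equals $1$ for $|k|\le\frac12$, and vanishes for $|k|\ge1$. We require
$$
(\log N)^\gamma\le\Lambda\le\infty,\qquad M:=1+\sum_k|k|^4|w_k|\le N^{1/6}.\tag{1.3}
$$
If $\gamma>d+4$, one may take $W_N=W$. For the Coulomb potential, one may take $\Lambda=N^\delta$ with $\delta<1/(6d+12)$.

**Definition 1.1.** A global classical solution $f$ of (1.2) is *damped* if the following hold for some $s\in(\theta,1)$ and $\lambda>0$.

- **(D1)** $f_{\rm in}$ is a positive $C^2$ probability density, and $|\partial^\alpha f_{\rm in}|\le C\langle v\rangle^{-d-3}$ for $|\alpha|\le2$.
- **(D2)** $|\rho_k(t)|\le Ce^{-\lambda(|k|+t)^s}$ for $k\ne0$.
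- **(D3)** The final state $g_\infty(z,v)=\lim_{t\to\infty}f(t,z+tv,v)$, which exists by Lemma 3.1, has Fourier transform $|\hat g_k(\eta)|\le Ce^{-\lambda(|k|+|\eta|)^s}$.
- **(D4)** The spatial average of $g_\infty$ satisfies the Penrose condition
$$
1+\widehat W(k)\int_0^\infty|k|^2t\,\hat g_0(kt)e^{-zt}\,dt\ne0\qquad(k\neq0,\ \operatorname{Re}z\ge0).
$$

We call $f$ *nondegenerate* if, for some $k\ne0$, the function $\hat g_k$ does not vanish identically on the line $\mathbb Rk$.

No smallness is assumed. When $d=1$, nondegeneracy just means that $g_\infty$ depends on $z$.

Let $(\bar X_i,\bar V_i)$ be the characteristic of (1.2) that starts at $Z_i$. Put $\rho_{N,k}=\frac1N\sum_je^{-ik\cdot X_j}$, and measure the error in $L^2_tH^{-d-3}_x$:
$$
\mathcal D_N(T)^2=\int_0^T\sum_{k\ne0}|k|^{-2d-6}\,|\rho_{N,k}(t)-\rho_k(t)|^2\,dt.
$$

**Theorem 1.2.** *Let $f$ be damped and assume (1.3). There are $c_0,C,T_0>0$ such that, for $N$ large and $T_0\le T\le c_0(\log N)^\gamma$, with probability at least $1-Ce^{-T^\theta}$,*
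$$
\mathcal D_N(T)\le N^{-1/2}e^{CT^\theta},\tag{1.4}
$$
$$
\sup_{t\le T}\Big(\|E_N-E\|_{L^\infty}+\max_i\big(|X_i-\bar X_i|+|V_i-\bar V_i|\big)\Big)\le M^2N^{-1/2}e^{CT^\theta}.\tag{1.5}
$$

The second theorem shows that this growth occurs.

**Theorem 1.3.** *Assume in addition that $f$ is nondegenerate and that $|\widehat W(k)|\ge C^{-1}|k|^{-\gamma}$ for $k\ne0$. There is $c>0$ such that, in the same range of $N$ and $T$, with probability at least $1-Ce^{-cT^\theta}$,*
$$
\mathcal D_N(T)\ge N^{-1/2}e^{cT^\theta}.\tag{1.6}
$$
*Moreover, at some time $t\le T$, the relative entropy of the $N$-particle law with respect to $f(t)^{\otimes N}$ is at least $e^{cT^\theta}$.*

**Corollary 1.4.** *Under the hypotheses of Theorem 1.3, let $T_N\to\infty$. Then $\mathcal D_N(T_N)=N^{-1/2+o(1)}$ in probability if and only if $T_N=o((\log N)^\gamma)$.*

The third theorem removes the cutoff for one-dimensional Coulomb particles, known as the sheet model. The force then has a jump. When two distinct particles coincide, we allow any value between its one-sided limits.

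**Theorem 1.5.** *Let $d=1$, $\widehat W(k)=\pm k^{-2}$ and $W_N=W$, and let $f$ be damped. Then (1.4) holds with $\theta=\frac12$, for every solution of (1.1). If $f$ is nondegenerate, then (1.6) and Corollary 1.4 hold as well.*

**Remark 1.6 (Examples).** Let $\widehat W\ge0$, let $\mu$ be the standard Maxwellian, and take $f_{\rm in}=\mu(v)(1+\epsilon\cos x_1)$ with $\epsilon$ small. For $s\in(\frac12,1)$, the main theorem of [2] gives (D2) with a constant $O(\epsilon)$, and $\|e^{\lambda'\langle\nabla\rangle^s}(g_\infty-\mu)\|_{L^2}=O(\epsilon)$ for some $\lambda'>0$. The $\hat g_k$ are uniformly Lipschitz, so (D3) follows. Condition (D4) follows because $\mu$ satisfies it with a uniform margin. Finally,
$$
g_\infty=f_{\rm in}-\int_0^\infty E(t,z+tv)\cdot\nabla\mu(v)\,dt+O(\epsilon^2\langle v\rangle^{-d-3}).
$$
The $e_1$-mode of the integral vanishes at $v_1=0$. So the $v_1$-marginal of the $e_1$-mode of $g_\infty$ is nonzero, and $f$ is nondegenerate.

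**Remark 1.7 (Damping down to the noise).** By (1.5), $\|E_N(t)\|_{L^\infty}\le Ce^{-ct^s}+M^2N^{-1/2+o(1)}$ for $t=o((\log N)^\gamma)$. Since $s>\theta$, this range includes the time at which the first term falls below the second.

**Remark 1.8 (Echo chains).** Growing echo chains were constructed by Bedrossian [1] and Zillinger [18], and recently by Zhao and Zi [17] and Luo [14], using specially prepared backgrounds or perturbations. Here the background is any nondegenerate damped solution, and the seed is the sampling noise.

**Remark 1.9 (What is not proved).** We show that the error exceeds $N^{-1/2}$ by a power of $N$ at time $c_0(\log N)^\gamma$. We do not show that it ever becomes of order one. We also do not remove the Coulomb cutoff for $d\ge2$, and its exponent is not optimized.

### 1.2. Notations

The measure on $\mathbb T^d$ has mass one, and $\rho[h]=\int h\,dv$. Densities are identified with their sequences of nonzero Fourier modes. For such a sequence $\sigma$, put
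$$
\mathsf E[\sigma]=-i\sum_kkw_k\sigma_ke^{ik\cdot x},\qquad \omega_k=|w_k|+|k|^{-d-5}.
$$
On the time interval under consideration we use the norms
$$
\|\sigma\|^2=\int\sum_k|\sigma_k|^2dt,\qquad \|\sigma\|_*^2=\int\sum_k\omega_k|\sigma_k|^2dt,\qquad \|\sigma\|_-^2=\int\sum_k|k|^{-2d-6}|\sigma_k|^2dt.
$$
Since $\sum_k|k|^4\omega_k\lesssim M$, we have
$$
\|\sigma\|_-\le\|\sigma\|_*\lesssim\|\sigma\|,\qquad \|\mathsf E[\sigma]\|_{L^2_{t,x}}\lesssim\|\sigma\|_*,\qquad \|\mathsf E[\sigma]\|_{L^2_tW^{1,\infty}_x}\lesssim M^{1/2}\|\sigma\|_*.\tag{1.7}
$$
Constants depend only on $f$, $W$, $\chi$ and $d$, and $N$ and $T_0$ are large. The letter $\mathcal G$ denotes any factor bounded by $e^{CT^\theta}$. It absorbs powers of $T$.

## 2. Outline of the proof and main ideas

### 2.1. Quasi-linearization

Let $\mathcal U(t,\tau)$ be the two-parameter propagator of $\partial_t+v\cdot\nabla_x+E\cdot\nabla_v$. Define
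$$
\mathcal K(t,\tau)\sigma=-\rho\big[\mathcal U(t,\tau)(\mathsf E[\sigma]\cdot\nabla_vf(\tau))\big],\qquad (\mathcal K_{t_0}\sigma)(t)=\int_{t_0}^t\mathcal K(t,\tau)\sigma(\tau)\,d\tau,
$$
and let $\mathcal R=(I-\mathcal K_0)^{-1}$ on $[0,T]$.

Let $\bar X(t;Z)$ be the characteristic that starts at $Z$. Put $\mathbf d(Z)_k(t)=e^{-ik\cdot\bar X(t;Z)}$, and define
$$
\zeta=\frac1N\sum_j\big(\mathbf d(Z_j)-\mathbb E\mathbf d\big),\qquad F^u=\mathbb E[u\,\mathbf d]=\rho[\mathcal U(t,0)(uf_{\rm in})]\quad\text{for }u\in L^2(f_{\rm in}).
$$
Thus $\zeta$ is the sampling noise, and $\mathcal R\zeta$ is the linear response to it.

As in the quasi-linearization of [3], we keep the background inside the propagator and compare the resulting Volterra kernel with an explicit one. Here the explicit kernel is that of the freely transported final state:
$$
(\mathcal K^\infty(t,\tau)\sigma)_k=-\sum_{l\ne0}w_l\,(k\cdot l)(t-\tau)\,\hat g_{k-l}(kt-l\tau)\,\sigma_l.\tag{2.1}
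$$

### 2.2. Plasma echoes and their control

Heuristically, (2.1) turns the mode $l$ at time $\tau$ into the mode $l-1$ at time $l\tau/(l-1)$, with a factor of order $\tau/l^\gamma$. For $l\sim cT^\theta$ this factor is large, and about $l$ such steps fit between $T/2$ and $T$.

In [3], following [2, 9], each echo is paid for by the decrease of a Gevrey radius between the times $\tau$ and $t$. Sampling noise has no regularity to spend. We therefore put the slowly varying exponent into a weight that depends on time alone, in the spirit of [15, Section 7]. Let $\phi(t)=(1+t)^\theta$ and $t_+=\max(t,\tau)$. The gap that we use is
$$
|\phi(t)-\phi(\tau)|\ge\theta\,|t-\tau|\,(1+t_+)^{\theta-1}.\tag{2.2}
$$

**Proposition 2.1.** *There is $A>0$ such that, if $0\le t_0\le T$ and $\sigma=F+\mathcal K_{t_0}\sigma$ on $[0,T]$, then*
$$
\|e^{-A|\phi-\phi(t_0)|}\sigma\|\lesssim\|e^{-A|\phi-\phi(t_0)|}F\|.\tag{2.3}
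$$
*Moreover, for all $k\ne0$ and $t\le T$,*
$$
\|\mathcal RF-F\|\le\mathcal G\|\mathsf E[F]\|_{L^2_{t,x}},\qquad \|\mathcal RF\|_*\le\mathcal G\|F\|_*,\qquad \mathbb E|(\mathcal R\zeta)_k(t)|^2\le\mathcal G/N.\tag{2.4}
$$

### 2.3. Growth of echo chains

For a general background, many chains of echoes contribute, and they could cancel. However, their total amplitude is a polynomial in the velocity frequency of the seed, and only the longest chain contributes to the leading coefficient. Chebyshev's extremal inequality then rules out cancellation at some frequency.

**Proposition 2.2.** *Under the hypotheses of Theorem 1.3, let $T_0\le T\le(\log N)^\gamma$. There are a mode $k_*$ with $0<|k_*|\lesssim T^\theta$ and a function $u$ with $\mathbb Eu=0$ and $\mathbb E|u|^2=1$ such that*
$$
\|(\mathcal RF^u)_{k_*}\|_{L^2(0,T)}\ge e^{c_1T^\theta}.
$$

### 2.4. The particles

In the setting of Theorem 1.5, the operator $\mathcal R$ is built from the truncated potential with $\Lambda=N^{1/100}$.

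**Proposition 2.3.** *In the setting of Theorem 1.2 or Theorem 1.5, outside an event of probability $Ce^{-T^\theta}$,*
$$
\|\rho_N-\rho-\mathcal R\zeta\|_-\le N^{-1/2}.\tag{2.5}
$$
*In the setting of Theorem 1.2, the bound (1.5) also holds outside this event.*

We now deduce the main results from these three propositions.

*Proof of Theorems 1.2, 1.3 and 1.5 and of Corollary 1.4.* By (2.4), $\mathbb E\|\mathcal R\zeta\|_-^2\le\mathcal G/N$. Markov's inequality and (2.5) give (1.4).

For the lower bound, take $k_*$ and $u$ from Proposition 2.2. Choose a functional $\ell(\sigma)=\int_0^T\sigma_{k_*}\bar\psi_*\,dt$ with $\|\psi_*\|_{L^2}=1$ and $\ell(\mathcal RF^u)\ge e^{c_1T^\theta}$. Put $\varphi(Z)=\ell(\mathcal R\mathbf d(Z))$. Then
$$
\ell(\mathcal R\zeta)=\frac1N\sum_j\big(\varphi(Z_j)-\mathbb E\varphi\big),\qquad \mathbb E\big[u(\varphi-\mathbb E\varphi)\big]=\ell(\mathcal RF^u).
$$
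So the real or the imaginary part of $\varphi$ has variance at least $\frac12e^{2c_1T^\theta}$. By (2.4), $\|\varphi\|_\infty\le\mathcal GM^{1/2}$. The Berry–Esseen theorem gives
$$
\mathbb P\big(\sqrt N|\ell(\mathcal R\zeta)|\le e^{c_1T^\theta/2}\big)\lesssim e^{-c_1T^\theta/2}+\mathcal GM^{1/2}N^{-1/2}.
$$
The last term is at most $e^{-T^\theta}$ if $c_0$ is small. Also $|\ell(\sigma)|\le|k_*|^{d+3}\|\sigma\|_-$, and $|k_*|^{d+3}\le T^C$. By (2.5),
$$
\|\rho_{N,k_*}-\rho_{k_*}\|_{L^2(0,T)}\ge\tfrac12N^{-1/2}e^{c_1T^\theta/2}
$$
with the stated probability. This proves (1.6).

It follows that $N\mathbb E|\rho_{N,k_*}(t)-\rho_{k_*}(t)|^2\ge e^{c_1T^\theta/2}$ at some $t\le T$. Under $f(t)^{\otimes N}$, Hoeffding's inequality bounds the mean of $\exp(\frac N8|\rho_{N,k_*}-\rho_{k_*}|^2)$ by a constant. The variational formula for the relative entropy gives the last claim of Theorem 1.3.

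Corollary 1.4 follows from (1.4) and (1.6), because $\mathcal D_N$ is nondecreasing. ∎

## 3. Linear estimates

### 3.1. The background

Put $g(t,z,v)=f(t,z+tv,v)$. The derivatives of $g$ correspond to the commuting vector fields $\nabla_x$ and $\nabla_v+t\nabla_x$ applied to $f$.

**Lemma 3.1.** *The limit $g_\infty$ exists, and for some $\lambda_1>0$,*
$$
|\partial^\alpha g(t)|\lesssim\langle v\rangle^{-d-3}\ \ (|\alpha|\le2),\qquad |\partial^\alpha(g(t)-g_\infty)|\lesssim e^{-\lambda_1t^s}\langle v\rangle^{-d-3}\ \ (|\alpha|\le1).\tag{3.1}
$$
*On bounded velocity sets, $f$ has a positive lower bound independent of $t$. Moreover,*
$$
|\nabla_vf|^2\lesssim(1+t)^2\langle v\rangle^{-d-3}f.\tag{3.2}
$$

*Proof.* The function $g$ is transported by the vector field $(-tE,E)(t,z+tv)$. By (D2), the $C^3$ norm of this field is $O(e^{-2\lambda_1t^s})$ for a suitable $\lambda_1$. Its flow therefore has uniformly bounded displacement, and uniformly bounded first and second derivatives. With (D1), this gives the first estimate and the lower bound. Integrating the equation for $g$ from $t$ to $\infty$ gives the second estimate.

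Finally, suppose that $0\le g\le B$ and $|\nabla^2g|\le B$ on a unit ball. Taylor's formula with step $\sqrt{g/B}$ gives $|\nabla g|^2\lesssim Bg$ at its centre. This proves (3.2). ∎

### 3.2. Comparison of the kernels

Let $\mathsf L=L^2(\langle v\rangle^{d+1}dx\,dv)$, let $\mathsf H$ be the corresponding $H^1$ space, and let $\mathcal U_0$ be the free transport group. Put $t_-=\min(t,\tau)$.

**Lemma 3.2.** *For all $t,\tau\ge0$,*
$$
\|\rho[\mathcal U(t,\tau)h]-\rho[\mathcal U_0(t-\tau)h]\|_{L^2}\lesssim(1+t_+)e^{-\lambda_1t_-^s}\|h\|_{\mathsf H},\tag{3.3}
$$
$$
\|\mathcal K(t,\tau)\sigma\|_{\ell^2}\lesssim(1+\tau)\|\mathsf E[\sigma]\|_{L^2},\tag{3.4}
$$
$$
\|\mathcal K(t,\tau)-\mathcal K^\infty(t,\tau)\|_{\ell^2\to\ell^2}\lesssim(1+t_+)^3e^{-\lambda_1t_-^s}.\tag{3.5}
$$

*Proof.* The characteristics preserve measure and change velocities by a bounded amount. So $\mathcal U$ is uniformly bounded on $\mathsf L$. Also $\rho:\mathsf L\to L^2$ is bounded. With (3.1), this gives (3.4). Estimate (3.3) follows from
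$$
\mathcal U(t,\tau)h-\mathcal U_0(t-\tau)h=-\int_\tau^t\mathcal U(t,\tau')\big[E(\tau')\cdot\nabla_v\,\mathcal U_0(\tau'-\tau)h\big]d\tau'.
$$

For (3.5), apply (3.3) to $h=\mathsf E[\sigma]\cdot\nabla_vf(\tau)$. Since $\gamma\ge2$, we have $\|h\|_{\mathsf H}\lesssim(1+\tau)^2\|\sigma\|_{\ell^2}$. Then replace $f(\tau)$ by $g_\infty(x-\tau v,v)$, using (3.1). The Fourier coefficients of the resulting expression are (2.1). ∎

### 3.3. Estimates of the resolvent

We use the Paley–Wiener–Gelfand theorem [10, Chapters 2 and 4] in the following form. Let $\lambda'\ge0$, $0<s<1$ and $\kappa\in L^1(\mathbb R_+,e^{\lambda'y^s}dy)$. If $1+\int_0^\infty\kappa e^{-zy}dy\ne0$ for $\operatorname{Re}z\ge0$, then $\delta+\kappa$ has a convolution inverse $\delta+r$, with $r$ in the same space.

*Proof of Proposition 2.1.* Conjugation by the weight in (2.3) multiplies $\mathcal K(t,\tau)$ by $e^{-A|\phi(t)-\phi(\tau)|}\le1$. We split the kernel into three parts.

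*The terms $l=k$ of (2.1).* For $t>t_0$ these act by convolution with $-w_k|k|^2t\,\hat g_0(kt)\mathbf 1_{t>0}$. For $t<t_0$ they act by the reflected complex conjugate kernel. The $L^1$ norm of this kernel is $O(|w_k|)$, so a Neumann series treats large $k$. For the finitely many other $k$ we have $w_k=\widehat W(k)$, and (D4) applies. The resolvent kernels are thus bounded in $L^1$, uniformly in $k$. So the identity minus this part has a bounded inverse, uniformly in $A$.

*The terms $l\ne k$ of (2.1).* Put
$$
P=1+|k-l|+|kt-l\tau|,\qquad r=|t-\tau|,\qquad y=r(1+t_+)^{\theta-1}.
$$
Then $|k|\le P|l|$. Since $kt-l\tau=(k-l)t+l(t-\tau)$ and $k\ne l$, we also have
$$
1+t_+\le2P(1+|l|r).
$$
By (2.2) and (D3), the weighted kernel is at most
$$
C\,|l|\,P\,e^{-\lambda(P-1)^s}\,\mathcal B,\qquad \mathcal B=|l|^{1-\gamma}\,r\,e^{-A\theta y}.
$$
If $|l|r\le1$, then $1+t_+\le4P$, so $\mathcal B\le(1+t_+)^{1-\theta}/(A\theta)\lesssim P/A$. If $|l|r\ge1$, then $|l|^{-1}\le4Pr/(1+t_+)$. Because $\gamma(\theta-1)=1-\gamma$,
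$$
\mathcal B\le(4P)^{\gamma-1}y^\gamma e^{-A\theta y}\lesssim P^{\gamma-1}A^{-\gamma}.
$$
For $A\ge1$ the weighted kernel is therefore at most
$$
CA^{-1}|l|\,e^{-c|k-l|^s-c|kt-l\tau|^s}.
$$
Integration in $\tau$ yields a factor $C/|l|$. Integration in $t$ yields $C/|k|$, and $|l|/|k|\le1+|k-l|$. By Schur's test, this part has norm $O(1/A)$.

*The difference $\mathcal K-\mathcal K^\infty$.* By (3.5), its weighted operator norm is at most the $L^2(dt\,d\tau)$ norm of
$$
C(1+t_+)^3e^{-\lambda_1t_-^s}e^{-A(\phi(t_+)-\phi(t_-))}.
$$
This is finite for $A=1$, because $s>\theta$. It tends to zero as $A\to\infty$, by dominated convergence.

For large $A$, a Neumann series now gives (2.3). The first two estimates in (2.4) follow from $\mathcal RF=F+\mathcal R\mathcal K_0F$, (3.4) and (1.7).

For the last estimate, fix $k$ and $t$, and put $\varphi(Z)=(\mathcal R\mathbf d(Z))_k(t)$. By Cauchy–Schwarz in $v$,
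$$
\|F^u(t)\|_{\ell^2}\le\|\rho(t)\|_\infty^{1/2}\|u\|_{L^2(f_{\rm in})}.
$$
Using $\mathcal RF^u=F^u+\mathcal K_0\mathcal RF^u$, (2.3) and (3.4), we obtain
$$
|\mathbb E[u\varphi]|=|(\mathcal RF^u)_k(t)|\le\mathcal G\|u\|_{L^2(f_{\rm in})}.
$$
By duality, $\mathbb E|\varphi|^2\le\mathcal G$. Since $(\mathcal R\zeta)_k(t)$ is the centred average of $N$ independent copies of $\varphi$, the proof is complete. ∎

## 4. Growth of echo chains

This section proves Proposition 2.2. By nondegeneracy, there is a primitive vector $q\in\mathbb Z^d$ such that the functions
$$
\Gamma_i(y)=\hat g_{-iq}(yq),\qquad y\in\mathbb R,
$$
do not all vanish for $i\ge1$. Let $n\ge1$ be the least index with $\Gamma_n\not\equiv0$.

Write $\tilde a(\xi)=\int a(y)e^{iy\xi}dy$. Choose an interval $I$ on which $|\tilde\Gamma_n|\ge c$. Choose a compactly supported Gevrey function $\psi(v)\ge0$, positive at some point with $q\cdot v\in I$, such that $\Psi(y)=\hat\psi(yq)$ satisfies $|\Psi(y)|\lesssim e^{-\lambda|y|^s}$. The function $\tilde\Psi$ is a multiple of the marginal of $\psi$ in the variable $q\cdot v$. Hence $\|\tilde\Psi\|_{L^2(I)}\ge c$.

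Let $m\approx T^\theta$ be an integer fixed below, and put
$$
J=2nm,\qquad k_*=nmq,\qquad \eta\in[JT/8,\,JT/4].
$$
By (1.3), $w_k=\widehat W(k)$ for $|k|\le J|q|$.

### 4.1. The chain

Put $\kappa_j(y)=|q|^2w_{jq}\,y\,\Gamma_0(y)\mathbf 1_{y>0}$. Define $a_J,\dots,a_1$ successively by
$$
\begin{aligned}
a_j+\kappa_j*a_j={}&\delta_{jJ}\Psi\\
&-\sum_{i=n}^{J-j}|q|^2w_{(j+i)q}\int_{\mathbb R}\Big(y-y'+\frac{i(\eta+y')}{j+i}\Big)\Gamma_i(y-y')\,a_{j+i}(y')\,dy'.
\end{aligned}\tag{4.1}
$$
Here $i$ is the summation index. By (D3), (D4) and the theorem quoted in Section 3.3, the inverses of $\delta+\kappa_j$ are uniformly bounded as measures with weight $e^{\lambda y^s/2}$.

**Lemma 4.1.** *For all $j$ and $y$,*
$$
|a_j(y)|\le\exp\big(CT^\theta\log T-\tfrac\lambda4|y|^s\big).\tag{4.2}
$$
*One can choose $m\approx T^\theta$ and $\eta$ so that $\|a_{nm}\|_{L^2(\mathbb R)}\ge e^m$.*

*Proof.* Put $\lambda_j=\frac\lambda4(1+j/J)$ and $A_j=\sup_y|a_j(y)|e^{\lambda_j|y|^s}$. For $i\ge1$,
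$$
|y'|\,e^{-(\lambda_{j+i}-\lambda_j)|y'|^s}\lesssim J^{1/s}.
$$
The function $|y|^s$ is subadditive, and $\eta\lesssim T^2$. So (4.1) and (D3) give $A_J\lesssim1$ and $A_j\le T^C\max_{j'>j}A_{j'}$. This proves (4.2).

Each step in (4.1) is affine in $\eta$ and lowers the index by at least $n$. Hence $a_{nm}$ is a polynomial in $\eta$ of degree at most $m$, with values in $L^2(\mathbb R)$. Only the chain consisting of $m$ steps of length $n$ contributes to the coefficient $b$ of $\eta^m$. Thus
$$
\tilde b=\tilde\Psi\;\tilde\Gamma_n^{\,m}\prod_{p=m+1}^{2m}\frac{-|q|^2w_{pnq}}{p}\;\prod_{p=m}^{2m}\frac1{1+\tilde\kappa_{pn}}.
$$
We have $|1+\tilde\kappa_j|\le C$ and $|w_{pnq}|\gtrsim m^{-\gamma}$. Restricting to $I$ gives
$$
\|b\|_{L^2}\ge(c_2m^{-\gamma-1})^m,
$$
with $c_2$ independent of $m$.

A real monic polynomial of degree $m$ has supremum at least $2(L/4)^m$ on an interval of length $L$. Apply this to $\operatorname{Re}\langle a_{nm},b\rangle/\|b\|_{L^2}^2$, with $L=JT/8\ge mT/4$. For some $\eta$,
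$$
\|a_{nm}\|_{L^2}\ge\big(c_2Tm^{-\gamma}/16\big)^m.
$$
Take $m=\lfloor(c_2T/16e)^\theta\rfloor$. ∎

### 4.2. Time-splitting

Put $t_0=\varepsilon T$, where $\varepsilon\le\frac1{16}$ is a constant so small that $A\phi(t_0)\le m/4$. We prescribe a perturbation at time $t_0$:
$$
h_0(x,v)=e^{iJq\cdot(x-t_0v)+i\eta q\cdot v}\,\psi(v),\qquad F(t)=\rho[\mathcal U(t,t_0)h_0].
$$
Let $\sigma$ solve $\sigma=F+\mathcal K_{t_0}\sigma$ on $[0,T]$. The free transport of $h_0$ has density
$$
F^\infty_k(t)=\delta_{k,Jq}\,\Psi(Jt-\eta).
$$

**Lemma 4.2.** *We have $\|\sigma_{k_*}\|_{L^2(t_0,T)}\ge e^{7m/8}$.*

*Proof.* Define $\sigma^{\rm app}_{jq}(t)=a_j(jt-\eta)$ for $1\le j\le J$, and let all other modes vanish. Insert this into $\sigma=F^\infty+\mathcal K^\infty_{t_0}\sigma$. For $k=jq$ and $l=j'q$, substitute
$$
y=jt-\eta,\qquad y'=j'\tau-\eta,\qquad j(t-\tau)=y-y'+(j'-j)\frac{\eta+y'}{j'}.
$$
The equation becomes (4.1) after the following changes:

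- the lower limit $t_0$ is replaced by $-\infty$;
- for $j'>j$, the upper limit $t$ is replaced by $+\infty$;
- the terms with $j'<j$, and the equations for $k\notin\{q,\dots,Jq\}$, are dropped.

The residual in the mode $k$ is therefore bounded by a sum over $1\le j'\le J$ of integrals of
$$
C|k|\,|t-\tau|\,|\hat g_{k-l}(kt-l\tau)|\,|a_{j'}(j'\tau-\eta)|.
$$
At each point of the domain of integration, one of the following holds.

1. $\tau\le t_0$.
2. $k=jq$ with $1\le j<j'$, and $\tau\ge t$.
3. $k=jq$ with $j>j'$ or $j<0$, and $t_0\le\tau\le t$.
4. $k\notin\mathbb Zq$, and $t_0\le\tau\le t$.

In cases 2–4 we have $|kt-l\tau|\ge\tau/|q|$. In case 4 this uses $\operatorname{dist}(k,\mathbb Rq)\ge1/|q|$. If $\tau\le T/16$, then $\eta-j'\tau\ge T/16$. In every case, therefore,
$$
|kt-l\tau|+|j'\tau-\eta|\ge cT.
$$
Moreover,
$$
|k||t-\tau|\le|kt-l\tau|+|k-l|\big(\eta+|j'\tau-\eta|\big).
$$
Use half of the decay in (D3) and (4.2) to integrate and to sum over $k$. The other half shows that the residual has norm at most $\exp(CT^\theta\log T-cT^s)$ on $[t_0,T]$.

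By (3.3) and (3.5), the same bound holds on $[t_0,T]$ for $F-F^\infty$ and for $(\mathcal K_{t_0}-\mathcal K^\infty_{t_0})\sigma^{\rm app}$. Since $s>\theta$, estimate (2.3) gives $\|\sigma-\sigma^{\rm app}\|\le1$ on $[t_0,T]$.

As $t$ ranges over $[t_0,T]$, the variable $nmt-\eta$ covers $[-T/8,T/8]$. By (4.2), the part of $a_{nm}$ outside this interval has $L^2$ norm at most one. Hence
$$
\|\sigma^{\rm app}_{k_*}\|_{L^2(t_0,T)}\ge(nm)^{-1/2}(e^m-1),
$$
and the lemma follows. ∎

*Proof of Proposition 2.2.* It remains to trace this perturbation back to time zero. Define
$$
h(t)=\mathcal U(t,t_0)h_0-\int_{t_0}^t\mathcal U(t,\tau)\big(\mathsf E[\sigma(\tau)]\cdot\nabla_vf(\tau)\big)d\tau.
$$
Then $\rho[h]=\sigma$ and $\iint h=0$. Put $u_0=h(0)/f_{\rm in}$. By the group property of $\mathcal U$, we have $\sigma=\mathcal RF^{u_0}$ and $\mathbb Eu_0=0$.

The propagator preserves $\|h/\sqrt f\|_{L^2}$. By Lemma 3.1,
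$$
\|u_0\|_{L^2(f_{\rm in})}\lesssim1+\int_0^{t_0}(1+\tau)\|\sigma(\tau)\|_{\ell^2}\,d\tau.
$$
The equations on $[0,t_0]$ and on $[t_0,T]$ are independent, and $\|F(t)\|_{\ell^2}\lesssim1$. So (2.3) on $[0,t_0]$ gives
$$
\|u_0\|_{L^2(f_{\rm in})}\le T^Ce^{A\phi(t_0)}\le e^{3m/8}.
$$
Normalizing $u_0$ and using Lemma 4.2, we obtain a response of size at least $e^{m/2}$. ∎

## 5. Estimates on the particles

We compare each particle with its mean-field characteristic, as in [13]. In preparation for Section 6, we allow additional forces:
$$
\ddot X_j=E_N(t,X_j)+b_j(t).
$$
Put $\xi_j=X_j-\bar X_j$ and $\sigma=\rho_N-\rho$. On an interval $[0,T']\subset[0,T]$, define
$$
S=\|\sigma\|_*,\qquad D=\max_j\sup_t\big(|\xi_j|+|\dot\xi_j|\big),\qquad B=\max_j\sup_t\Big|\int_0^tb_j\Big|.
$$

Let $G(t,\tau;Z)$ solve
$$
\partial_t^2G=\nabla E(t,\bar X(t;Z))\,G,\qquad G=0,\quad \partial_tG=I\quad\text{at }t=\tau.
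$$
Thus $G$ is the derivative of the position at time $t$ with respect to the velocity at time $\tau$. By the proof of Lemma 3.1, $|G|+|\partial_\tau G|\le T^C$. Put
$$
\Theta_{kl}(t,\tau;Z)=\big(k\cdot G(t,\tau;Z)l\big)\,e^{-ik\cdot\bar X(t;Z)+il\cdot\bar X(\tau;Z)}.
$$
An integration by parts in $v$ shows that
$$
(\mathcal K(t,\tau)\sigma)_k=-\sum_lw_l\,\mathbb E\Theta_{kl}\;\sigma_l.
$$
Let $\Delta$ be the Volterra operator obtained from $\mathcal K_0$ by replacing $\mathbb E\Theta_{kl}$ with $\frac1N\sum_j\Theta_{kl}(Z_j)-\mathbb E\Theta_{kl}$.

**Lemma 5.1.** *We have*
$$
D\le\mathcal G\big(\|\mathsf E[\sigma]\|_{L^2_tL^\infty_x}+B+N^{-1}\big),\tag{5.1}
$$
$$
\sigma=\zeta+\mathcal K_0\sigma+\Delta\sigma+R^b+R,\qquad \|R\|_*\le\mathcal GM^{1/2}\big(D^2+M^{1/2}SD+N^{-1}\big).\tag{5.2}
$$
*Here*
$$
R^b_k=-\frac iN\sum_jk\cdot\xi_j^b\,e^{-ik\cdot\bar X_j},\qquad \xi_j^b(t)=\int_0^tG(t,\tau;Z_j)b_j(\tau)\,d\tau,\qquad |\xi_j^b|\le\mathcal GB.
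$$

*Proof.* By (D2) and (1.3),
$$
\|E_N-E-\mathsf E[\sigma]\|_\infty\lesssim e^{-c\Lambda^s}\lesssim N^{-1}.
$$
Integrating the equation for $\xi_j$ once gives
$$
|\dot\xi_j(t)|\le B+\int_0^t\big(\|\nabla E\|_\infty|\xi_j|+\|\mathsf E[\sigma]\|_\infty+CN^{-1}\big)d\tau.
$$
We have $|\xi_j(t)|\le t\sup_{\tau\le t}|\dot\xi_j(\tau)|$ and $\int_0^\infty t\|\nabla E\|_\infty dt<\infty$. Gronwall's inequality proves (5.1).

Next, Taylor's formula gives
$$
\ddot\xi_j=\nabla E(t,\bar X_j)\xi_j+\mathsf E[\sigma](t,\bar X_j)+b_j+O\big(D^2+D\|\nabla\mathsf E[\sigma]\|_\infty+N^{-1}\big).
$$
Solve this equation with $G$, and insert the result into
$$
e^{-ik\cdot X_j}=e^{-ik\cdot\bar X_j}(1-ik\cdot\xi_j)+O(|k|^2D^2).
$$
Averaging in $j$ gives the identity in (5.2). By (1.7),
$$
|R_k|\le\mathcal G|k|^2\big(D^2+M^{1/2}SD+N^{-1}\big),
$$
which gives the bound on $R$. The bound on $\xi_j^b$ follows by integrating by parts in $\tau$. ∎

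*Proof of Proposition 2.3 in the setting of Theorem 1.2.* Here $b_j=0$. By independence, $\mathbb E\|\zeta\|_*^2\le\mathcal GM/N$. Since $|\Theta_{kl}|\le T^C|k||l|$, the squared Hilbert–Schmidt norm of $\Delta$ for $\|\cdot\|_*$ has expectation at most $\mathcal GM^2/N$. The velocities have bounded second moments, so
$$
\mathbb E\sup_{t\le T}|\zeta_k|\le\mathbb E|\zeta_k(0)|+\int_0^T\mathbb E|\dot\zeta_k|\,dt\le\mathcal G|k|N^{-1/2}.
$$
By Markov's inequality, outside an event of probability $Ce^{-T^\theta}$,
$$
\|\zeta\|_*\le\mathcal G\sqrt{M/N},\qquad \|\Delta\|_{*\to*}\le\mathcal GMN^{-1/2},\qquad \sum_k|k||w_k|\sup_t|\zeta_k|\le\mathcal GMN^{-1/2}.\tag{5.3}
$$

Choose $c_0$ so that each of the finitely many factors $\mathcal G$ below is at most $N^{1/100}$. By (5.1) and (1.7), $D\le\mathcal G(M^{1/2}S+N^{-1})$. Applying $\mathcal R$ to (5.2) gives
$$
S\le\mathcal G\big(M^{1/2}N^{-1/2}+MN^{-1/2}S+M^{3/2}S^2\big).
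$$
The quantity $S$ is continuous in $T'$ and vanishes at $T'=0$. Since $M\le N^{1/6}$, a continuity argument gives $S\le\mathcal GM^{1/2}N^{-1/2}$ on $[0,T]$. Therefore
$$
\|\sigma-\mathcal R\zeta\|_*\le\mathcal GM^{5/2}N^{-1}\le N^{-1/2},\qquad D\le\mathcal GMN^{-1/2}.
$$
This proves (2.5). Finally, $|\sigma_k|\le|\zeta_k|+|k|D$, and the last bound in (5.3) gives (1.5). ∎

## 6. The sheet model

It remains to prove Proposition 2.3 in the setting of Theorem 1.5. Put
$$
\Lambda=N^{1/100},\qquad D_0=N^{-1/2}\Lambda^{1/8},\qquad \beta=\Lambda^{-1/3},\qquad p(x)=\Lambda(1+\Lambda|x|)^{-2},
$$
where $|x|$ is the distance to $0$ on $\mathbb T$. Then $M\lesssim\Lambda^3$. Choose $c_0$ so that all factors $\mathcal G$ below are at most $\Lambda^{1/100}$.

Split the force as $-W'=K_\Lambda+K^>$, where $K_\Lambda$ is the truncated force. The derivative of $-W'$ is a Dirac mass plus a constant, and $K^>$ is odd. Hence
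$$
|K_\Lambda'|\lesssim1+p,\qquad |K^>|\lesssim\Lambda^{-1}p,\qquad |(K^>)'|\lesssim p\ \text{ away from }0.
$$
Write $X_{ij}=X_i-X_j$, and similarly for $\bar X$, $\bar V$ and $\xi$. Lemma 5.1 applies to the truncated potential, with
$$
b_i=\frac1N\sum_{j\ne i}K^>(X_{ij}).
$$

We work on the event where (5.3) and the following three estimates hold. First, for all $t\le T$ and all intervals $I\subset\mathbb T$ and $I'\subset\mathbb R$,
$$
\tfrac1N\#\{j:\bar X_j(t)\in I,\ \bar V_j(t)\in I'\}\lesssim|I|\min(1,|I'|)+N^{-9/10}.\tag{6.1}
$$
Second,
$$
\max_i\sup_{t\le T}\Big|\int_0^t\frac1N\sum_{j\ne i}K^>(\bar X_{ij})\,d\tau\Big|\lesssim T(N\Lambda)^{-1/2}\log N.\tag{6.2}
$$
Third,
$$
\|\mathsf E[\mathcal R\zeta]\|_{L^2_tL^\infty_x}\le\mathcal GN^{-1/2}\log\Lambda.\tag{6.3}
$$

These hold outside an event of probability $Ce^{-T^\theta}$, for the following reasons.

- For (6.1), $f$ and $\rho$ are bounded, and all speeds are at most $N$ with probability $1-O(1/N)$. Apply Bernstein's inequality to times and endpoints on a grid of mesh $N^{-3}$.
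- For (6.2), condition on $Z_i$. The time integrals are independent in $j$, bounded by $CT$, and of variance $O(T^2/\Lambda)$. Their mean is $O(T/N)$, by (D2). Apply Bernstein's inequality on the same time grid.
- Estimate (6.3) follows from (2.4), the bound $\sum_k|k||w_k|\lesssim\log\Lambda$, and Markov's inequality.

**Lemma 6.1.** *If $D\le D_0$ on $[0,T']$, then $B\le N^{-1/2}\Lambda^{-1/5}$ on this interval.*

*Proof.* In view of (6.2), we estimate the average in $j$ of
$$
\int_0^t\big[K^>(X_{ij})-K^>(\bar X_{ij})\big]d\tau.
$$
Let $\vartheta=\vartheta(\bar V_{ij}(\tau)/\beta)$ be a smooth cutoff that vanishes for $|\bar V_{ij}|\le\beta$ and equals one for $|\bar V_{ij}|\ge2\beta$.

*Slow encounters.* The integrand multiplied by $1-\vartheta$ is at most
$$
C\big(\mathbf 1_{|\bar X_{ij}|\le2D_0}+D_0\,p(\bar X_{ij})\big)\mathbf 1_{|\bar V_{ij}|\le2\beta}.
$$
By (6.1), this part contributes $O(TD_0\beta)$.

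*Fast encounters.* Put $Y_a=\bar X_{ij}+a\xi_{ij}$ for $0\le a\le1$. On the support of $\vartheta$ we have $|\dot Y_a|\ge\beta/2$. The forces are bounded, so $|\ddot Y_a|\lesssim1$ and $|\dot\vartheta|\lesssim1/\beta$. Also $p(Y_a)\lesssim p(\bar X_{ij})$. If $K^>$ is first mollified, then
$$
\int_0^t\vartheta\,\big[K^>(Y_1)-K^>(Y_0)\big]d\tau=\int_0^1\!\!\int_0^t\frac{\vartheta\,\xi_{ij}}{\dot Y_a}\,\frac d{d\tau}K^>(Y_a)\,d\tau\,da.
$$
Integration by parts in $\tau$ bounds this by
$$
CD_0\,\beta^{-2}\Lambda^{-1}\Big(p(\bar X_{ij}(t))+\int_0^tp(\bar X_{ij})\,d\tau\Big).
$$
The bound survives the removal of the mollifier, because $Y_0$ and $Y_1$ cross $0$ transversally on the support of $\vartheta$. By (6.1), this part contributes $O(TD_0\beta^{-2}\Lambda^{-1})$.

Both contributions are $O(TN^{-1/2}\Lambda^{-5/24})$. Since $T\lesssim(\log N)^2$, the lemma follows. ∎

*Proof of Proposition 2.3 in the setting of Theorem 1.5.* Suppose that $D\le D_0$ on $[0,T']$. Since $|\sigma_k-\zeta_k|\le|k|D_0$, we have $S\le\mathcal GM^{1/2}D_0$. By (5.2) and (5.3),
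$$
\|\Delta\sigma+R\|_*\le\mathcal GM^{5/2}D_0^2\le N^{-9/10}.
$$
Next,
$$
\mathsf E[R^b](x)=-\frac1N\sum_j\xi_j^b\,K_\Lambda'(x-\bar X_j).
$$
Hence (6.1) gives $\|\mathsf E[R^b]\|_\infty\le\mathcal GB$. We also have $\|R^b\|_-\le\mathcal GB$. Write
$$
\sigma-\mathcal R\zeta=R^b+(\mathcal RR^b-R^b)+\mathcal R(\Delta\sigma+R).
$$
By (2.4), the middle term has norm $\|\cdot\|$ at most $\mathcal GB$. In dimension one, this norm controls the field in $L^2_tL^\infty_x$. Using (1.7) for the last term, and then Lemma 6.1, we obtain
$$
\|\sigma-\mathcal R\zeta\|_-+\|\mathsf E[\sigma-\mathcal R\zeta]\|_{L^2_tL^\infty_x}\le\mathcal GB+\mathcal GM^{1/2}N^{-9/10}\le N^{-1/2}.
$$
Now (5.1) and (6.3) give
$$
D\le\mathcal GN^{-1/2}\log\Lambda\le D_0/2.
$$
By continuity, the bound $D\le D_0$ holds on all of $[0,T]$. This proves (2.5). ∎
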